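\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kbar}{{\bar k}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\Hhat}{{\hat H}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Ab}{\overline{\mathcal A}}
\newcommand{\Bb}{\overline{\mathcal B}}
\newcommand{\Nb}{\overline{\mathcal N}}
\newcommand{\Ob}{\overline{\mathcal O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

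\begin{document}

\title[A subexponential lower bound for canonical heights]{A subexponential lower bound for dynamical canonical heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every rational map over a number field, we show that a wandering point of degree $D$ has canonical height at least $\exp(-CD^{3/4+\eps})$. The proof rests on an analogue of the dynamical Lehmer conjecture for curves in $\PP^1\times\PP^1$, which we establish in full. The same method lowers the exponent in Masser's bound for arbitrary elliptic curves from $3$ to $2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Fix a number field $k$ and a rational function $\varphi\in k(T)$ of degree $d\geq 2$, with canonical height $\hhat=\hhat_\varphi$. A point $x\in\PP^1(\kbar)$ is \emph{wandering} if its orbit is infinite, or equivalently if $\hhat(x)>0$. The dynamical Lehmer conjecture \cite[Conjecture 3.25]{Silverman} predicts that a wandering point of degree $D=[k(x):k]$ satisfies $\hhat(x)\geq c/D$.

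Baker \cite{Baker} deduced from his lower bound for sums of Green's functions that a field of degree $D$ contains $O(D\log D)$ points of height $O(1/D)$. Applied to the iterates of $x$, this gives
\begin{equation}\label{BakerBound}
\hhat(x)\geq \exp(-CD\log 2D).
\end{equation}
To our knowledge, nothing better has been available for a general map. Our main result saves a power of $D$ in the exponent:

\begin{theorem}\label{MainTheorem}
For every $\eps>0$ there is a constant $C$, depending on $\varphi$, $k$ and $\eps$, such that every wandering point $x\in\PP^1(\kbar)$ of degree $D$ over $k$ satisfies
\[
\hhat(x)\geq \exp\bigl(-CD^{3/4+\eps}\bigr).
\]
\end{theorem}

In particular, if $a\in\PP^1(k)$ is wandering, then every solution of $\varphi^n(x)=a$ has degree $\gg_\eps n^{4/3-\eps}$, where (\ref{BakerBound}) gives $n/\log n$.

\medskip

Much stronger bounds are known for maps with extra structure. Call $\varphi$ \emph{exceptional} if it is conjugate to a power map, to $\pm$ a Chebyshev polynomial, or to a Latt\`es map. Exceptional maps come from algebraic groups, and for them the theorems of Dobrowolski \cite{Dobrowolski} and Masser \cite{Masser} give bounds polynomial in $1/D$. Habegger and Schmidt \cite{HS} obtained the bound $c/D^2$ for a class of postcritically finite hyperbolic polynomials of prime power degree. Mello \cite{Mello1} obtained $D^{-1-o(1)}$ for monic integral polynomials congruent to $T^{p^r}+c$ modulo $p$. Both of these arguments use an iterate of $\varphi$ which lifts Frobenius, and a general map has no such iterate.

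Baker's count has the right exponent for $\varphi(T)=T^2$, because of the roots of unity. An improvement on (\ref{BakerBound}) should therefore use more than the fact that the iterates of $x$ are small points in one field. We use the fact that they are pairwise non-conjugate. Suppose there are many more than $D^{3/4}$ of them. Linear algebra in $\RR^D$ then shows that the Galois orbits of the pairs $(\varphi^i(x),\varphi^j(x))$ deviate from equidistribution by about $D^{-1/2}$, as random sets would. We will prove that small points of $\PP^1\times\PP^1$ are, with few exceptions, distributed more evenly than that.

\begin{remark}
Theorem~\ref{MainTheorem} falls well short of a polynomial bound, the problem raised in \cite{Baker}, which remains open. Its constant is not effective, because the proof of Theorem~\ref{GapTheorem} below uses compactness.
\end{remark}

\subsection{The height of a curve}\label{HeightSection}

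Our results are unaffected by a finite extension of $k$, so we assume that $k$ is totally imaginary. Fix an embedding $\kbar\subset\CC$, and let $v$ be the resulting place of $k$. For a place $w$ put $\delta_w=[k_w:\QQ_w]/[k:\QQ]$, and put $\delta=\delta_v$. Let $\Hhat_w$ be the homogeneous local height of a fixed lift of $\varphi$ to $\mathbb A^2$, as in \cite{Baker}. Let $\mu$ be the canonical measure on $\PP^1(\CC)$. It has continuous local potentials and no atoms, and its support is the Julia set $J$. We normalize $dd^c\log|z|$ to be the unit mass at $0$. Distances are chordal, and $\omega$ is spherical area, scaled to have mass $1$.

The functions $\Hhat_w$ make $\mathcal O(1)$ into a nef adelic line bundle $\Lb$ with height function $\hhat$, and $\Lb^2=0$ \cite{Zhang}. All arithmetic intersection numbers are divided by the degree of the ground field over $\QQ$. On $Y=\PP^1\times\PP^1$, with projections $p_1,p_2$, set
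\[
\Lb_i=p_i^*\Lb,\qquad \Mb=\Lb_1+\Lb_2,\qquad \Theta=p_1^*\mu+p_2^*\mu,
\]
and write $\hhat(x,y)=\hhat(x)+\hhat(y)$. Every triple product of $\Lb_1$ and $\Lb_2$ vanishes. For a continuous function $u$ on the complex points of a variety, $\Ob(u)$ is the trivial bundle with $\|1\|_v=e^{-u}$ and with the trivial metric at the other places.

For an irreducible curve $V\subset Y_{\kbar}$, let $\deg V$ be the sum of the degrees of its two projections, and define its height by
\[
m(V)=\Lb_1\cdot\Lb_2\cdot V\ \geq 0.
\]
This is a dynamical Mahler measure. Indeed, let $G\neq0$ be a form of bidegree $(N,N)$ over $k$, and put $\|G\|_w=|G(z,z')|_w\,e^{-N\Hhat_w(z)-N\Hhat_w(z')}$. The induction formula for intersection numbers \cite{CLT} gives
\begin{equation}\label{Mahler}
\sum_V \ord_V(G)\,m(V)=\sum_w\delta_w\int\log\|G\|_w\;c_1(\Lb_1)_w\,c_1(\Lb_2)_w,
\end{equation}
where the measures on the right are probability measures, equal to $\mu\times\mu$ at $v$.

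We will use three results from Arakelov theory.
\begin{itemize}
\item[(Z)] \emph{Zhang's inequality} \cite{Zhang}. The essential minimum $e(V)$ of $\hhat$ on $V$ satisfies $m(V)\leq e(V)\deg V\leq 2m(V)$.
\item[(Y)] \emph{Yuan's inequality} (\cite[Theorem 2.2]{Yuan}; see \cite[\S5.2]{YZbook} for the adelic form). If $\Ab,\Bb$ are nef adelic $\QQ$-line bundles on $Y$ and $\Ab^3>3\Ab^2\Bb$, then some multiple of $\Ab-\Bb$ has a nonzero section of norm at most $1$ everywhere.
\item[(H)] \emph{The Hodge index theorem} \cite[Theorem 1.3]{YZ}. If $\Nb$ is an integrable adelic $\QQ$-line bundle of degree $0$ on a smooth projective curve over a number field, then $\Nb^2\leq0$. If equality holds, then the height function of $\Nb$ is constant.
\end{itemize}

\subsection{Lehmer's problem for curves}

A \emph{fibre} is a curve $\{x\}\times\PP^1$ or $\PP^1\times\{x\}$. Its height is $\hhat(x)$. For all other curves there is a gap which depends neither on the degree nor on the field of definition.

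\begin{theorem}\label{GapTheorem}
Suppose $\varphi$ is not exceptional. There is a constant $\gamma>0$ such that every irreducible curve $V\subset Y_\kbar$ which is not a fibre satisfies
\[
m(V)=0\qquad\text{or}\qquad m(V)\geq\gamma.
\]
\end{theorem}

Ghioca, Nguyen and Ye \cite{GNY} proved the dynamical Bogomolov conjecture for such curves: $m(V)=0$ only when $V$ is preperiodic under $(\varphi,\varphi)$. By (Z), Theorem~\ref{GapTheorem} turns their theorem into the estimate
\[
e(V)\geq \gamma/\deg V
\]
for every non-preperiodic curve other than a fibre. Components of the iterated preimages of one such curve show that the dependence on $\deg V$ is optimal.

In the language of Carter, Lal\'in, Manes, Miller and Mocz \cite{CLMMM}, the theorem answers Lehmer's question for the dynamical Mahler measure of absolutely irreducible polynomials which involve two variables. Some hypothesis on $\varphi$ is needed: for $\varphi(T)=T^2$, the height of the curve $y=\alpha x$ is the Weil height of $\alpha$.

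\subsection{Application to elliptic curves}

For Latt\`es maps the group law supplies many more small points than iteration does, and our method gives a polynomial bound. We prove the following in \S\ref{EllipticSection}.

\begin{theorem}\label{EllipticTheorem}
There is an absolute constant $\kappa_0$ with the following property. For every elliptic curve $E/k$ there is $c>0$ such that every non-torsion point $P\in E(\kbar)$ of degree $D$ over $k$ has N\'eron--Tate height
\[
\hhat_E(P)\geq \frac{c}{D^2(\log 3D)^{\kappa_0}}.
\]
\end{theorem}

\begin{remark}
The best bound in the literature that holds for all $E$ is Masser's $cD^{-3}(\log 3D)^{-2}$ \cite{Masser}, which is recovered in \cite{Baker}. Better exponents require a hypothesis on $E$. Laurent \cite{Laurent} obtained $1+\eps$ for curves with complex multiplication. Mello \cite{Mello2} recently obtained $1+\eps$ from a suitable supersingular prime, which is known to exist when $\QQ(j_E)$ has a real embedding. For non-integral $j_E$, Hindry and Silverman \cite{HiSi} obtained $2+\eps$ and David \cite{David} obtained $15/8+\eps$. Theorem~\ref{EllipticTheorem} is new for the curves not covered by these results.
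\end{remark}

\section{Discussion and proof of the main result}

\subsection{An equidistribution theorem with few exceptions}

For a continuous function $\Phi$ on $Y(\CC)$ and a point $P\in Y(\kbar)$, define
\[
\Delta_\Phi(P)=\frac1{[k(P):k]}\sum_{\sigma}\Phi(\sigma P)-\int\Phi\,d(\mu\times\mu),
\]
where $\sigma P$ runs over the conjugates of $P$ over $k$. Define $\Delta_\psi(x)$ in the same way for a function $\psi$ on $\PP^1(\CC)$.

\begin{definition}
Let $R\geq1$ be an integer. A function $\Phi$ on $Y(\CC)$ is \emph{$R$-admissible} if $\Phi=u_1-u_2$, where the $u_i$ are continuous, $0\leq u_i\leq1$, and $dd^cu_i+R\,\Theta\geq0$.
\end{definition}

We have $\omega=\mu+dd^cg_0$ for a continuous function $g_0$. Hence every smooth real function on $Y(\CC)$ has a nonzero multiple which is $1$-admissible.

The next theorem is our main technical result. It holds for every $\varphi$, exceptional or not.

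\begin{theorem}\label{TechnicalTheorem}
There is a constant $C_0$, depending only on $\varphi$ and $k$, with the following property. Let $\Phi$ be $R$-admissible, and let $B\geq1$ be such that $|\Phi(P)-\Phi(P')|\leq B\operatorname{dist}(P,P')^{1/2}$ on $Y(\CC)$. Let $\beta,\gamma\in(0,1]$, put $\ell=\log(3BR/\beta\gamma)$, and let
\[
\Lambda\geq \frac{C_0R\,\ell^2}{\gamma\beta^2}.
\]
Then there is a reduced, possibly empty, curve $W\subset Y$ defined over $k$ such that:
\begin{itemize}
\item[(a)] $\deg W\leq\Lambda$, and $m(V)<\gamma$ for each component $V$ of $W_\kbar$;
\item[(b)] at most $\Lambda^2$ points $P\in Y(\kbar)$ outside $W$ satisfy both $\hhat(P)\leq1/\Lambda$ and $|\Delta_\Phi(P)|\geq\beta$.
\end{itemize}
\end{theorem}

\begin{cor}\label{OneVariable}
Suppose that $\Phi(x,y)=\psi(x)$ in Theorem~\ref{TechnicalTheorem}. Then at most $\Lambda$ points $x\in\PP^1(\kbar)$ satisfy both $\hhat(x)\leq1/\Lambda$ and $|\Delta_\psi(x)|\geq\beta$.
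\end{cor}

\begin{proof}
For such an $x$, the point $(x,y)$ satisfies the two conditions in (b) for each of the infinitely many preperiodic $y$. So $W$ contains the fibre $\{x\}\times\PP^1$.
\end{proof}

\begin{remark}
Estimates like Corollary~\ref{OneVariable} are due to Favre and Rivera-Letelier \cite{FRL} and, on elliptic curves, to Baker and Petsche \cite{BP}. Yap \cite{Yap} proved a quantitative equidistribution theorem for polarized systems of any dimension. What we need from Theorem~\ref{TechnicalTheorem} is the size of $\Lambda$, together with the information in (a) about the exceptional curve.
\end{remark}

\subsection{Proof of Theorem~\ref{TechnicalTheorem}}

The proof has three steps. We perturb the metric by $\Phi$ and find a small section, following the variational method of Szpiro, Ullmo and Zhang \cite{SUZ} in the form given by Yuan \cite{Yuan}. The product formula then forces this section to vanish to high order at every badly distributed small point. Finally, (\ref{Mahler}) controls the multiple components of its divisor, and B\'ezout's theorem counts the remaining points.

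Write $\Phi^0=\Phi-\int\Phi\,d(\mu\times\mu)$.

\begin{lemma}\label{SmallSection}
Let $\Phi$ be $R$-admissible, and let $\epsilon$ be rational with $0<\epsilon\leq1/(22R)$. For some $N\geq1$ there is a form $G\neq0$ of bidegree $(N,N)$ over $k$ with
\[
\log\|G\|_v\leq N\epsilon\,(\Phi^0+22\epsilon R),\qquad \log\|G\|_w\leq0\quad(w\neq v).
\]
\end{lemma}

\begin{proof}
After adding a constant to $u_1$ or $u_2$, we have $\Phi^0+22\epsilon R=u_1-u_2$ with $0\leq u_i\leq3$. The bundles $\Ab_i=R\Mb+\Ob(u_i)$ are semipositive and have nonnegative height functions, so they are nef. Note that $\Mb^3=0$ and $\Mb^2\Ob(u)=2\delta\int u\,d(\mu\times\mu)$. Comparing $\Ab_i$ with $R\Mb+\Ob(3)$ gives
\[
\Mb\,\Ab_1\Ab_2\leq12\delta R,\qquad \Ab_1^2\Ab_2\leq18\delta R^2.
\]
Products of nef bundles are nonnegative, so
\begin{align*}
(\Mb+\epsilon\Ab_1)^3&-3\epsilon(\Mb+\epsilon\Ab_1)^2\Ab_2\\
&\geq3\epsilon\Mb^2(\Ab_1-\Ab_2)-6\epsilon^2\Mb\,\Ab_1\Ab_2-3\epsilon^3\Ab_1^2\Ab_2\\
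&\geq\delta\epsilon^2R\,(132-72-54\epsilon R)>0.
\end{align*}
Now apply (Y) to $(\Mb+\epsilon\Ab_1)-\epsilon\Ab_2=\Mb+\Ob(\epsilon(u_1-u_2))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TechnicalTheorem}]
It suffices to treat the points with $\Delta_\Phi(P)\leq-\beta$, since we can then repeat the argument for $-\Phi$ and increase $C_0$. Let $c_1\leq1/88$ be a small constant, to be fixed below. The constants $C_1,C_2,C_3,c_2$ will depend only on $\varphi$ and $k$, and not on $c_1$. Choose a rational $\epsilon$ with
\[
\frac{c_1\gamma\beta}{2R\ell}\leq\epsilon\leq\frac{c_1\gamma\beta}{R\ell},
\]
so that $22\epsilon R\leq\beta/4$. Let $G$ be the form given by Lemma~\ref{SmallSection}.

Let $P=(x,y)$ satisfy $\Delta_\Phi(P)\leq-\beta$ and $\hhat(P)\leq\delta\epsilon\beta/4$, and let $t$ be the multiplicity of $G$ at $P$. We work in a product of standard affine charts containing $P$. To fix notation, suppose $x,y\neq\infty$. Let $a\in k(P)$ be a nonzero Taylor coefficient of $G$ at $P$ of total order $t$.

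Let $S$ be a finite set of places, containing the archimedean ones, outside which $\Hhat_w(z_0,z_1)=\log\max(|z_0|_w,|z_1|_w)$. The local Green's functions are H\"older continuous at every place \cite{FRL,KS}. So there is $\alpha\in(0,1]$ such that, for $w\in S$ and $z,z'\in\CC_w$,
\[
|\Hhat_w(z,1)-\Hhat_w(z',1)|\leq C_1r^\alpha\qquad\text{whenever }|z-z'|_w\leq r\leq1.
\]
Apply Cauchy's inequality around each conjugate $\sigma P$, on the polydisc of radius $r$ if $w\in S$ and of radius $1$ otherwise. We get
\[
\log|\sigma a|_w\leq N\Hhat_w(\sigma x,1)+N\Hhat_w(\sigma y,1)+\mathcal E_w.
\]
Here $\mathcal E_w=0$ for $w\notin S$, and $\mathcal E_w=2C_1Nr^\alpha+t\log(1/r)$ for $w\in S\smallsetminus\{v\}$. At $v$ we have this last expression plus $N\epsilon(\Phi^0(\sigma P)+\beta/4+C_1Br^{1/2})$. Averaging over $\sigma$ and using the product formula gives
\[
0\leq N\hhat(P)+C_2\bigl(Nr^\alpha+t\log(1/r)\bigr)+\delta N\epsilon\bigl(-\tfrac34\beta+C_1Br^{1/2}\bigr).
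\]
Take $r=(\epsilon\beta/C_3B)^{2/\alpha}$, with $C_3$ so large that $C_2r^\alpha+\delta\epsilon C_1Br^{1/2}\leq\delta\epsilon\beta/4$. Then $C_2t\log(1/r)\geq\delta N\epsilon\beta/4$. Since $\log(1/r)\ll\ell\log(1/c_1)$, we conclude that
\begin{equation}\label{Multiplicity}
t\geq t_0:=\frac{c_2N\epsilon\beta}{\ell\log(1/c_1)}.
\end{equation}

Let $W$ be the union of the curves $V$ with $\ord_V(G)>t_0/2$. It is defined over $k$, and $\deg W\leq4N/t_0$. By (\ref{Mahler}) and Lemma~\ref{SmallSection},
\[
\sum_V\ord_V(G)\,m(V)\leq22\delta N\epsilon^2R.
\]
So every component $V$ of $W$ satisfies
\[
m(V)<\frac{44\delta N\epsilon^2R}{t_0}\leq\frac{44\delta\,c_1\log(1/c_1)}{c_2}\,\gamma.
\]
We fix $c_1$ so that the right side is at most $\gamma$.

Let $\Sigma$ be a finite set of points outside $W$ at which $G$ has multiplicity at least $t_0$. Choose affine coordinates in which all points of $\Sigma$ are finite. Remove from $G$ the factors supported on $W$, and call the resulting polynomial $G_1$. Each irreducible factor of $G_1$ has multiplicity at most $t_0/2$. Hence a general linear combination $G_2$ of the partial derivatives of $G_1$ of order at most $t_0/2$ is coprime to $G_1$. At each point of $\Sigma$, the polynomials $G_1$ and $G_2$ have multiplicities at least $t_0$ and $t_0/2$. B\'ezout's theorem on $Y$ gives $\#\Sigma\cdot t_0^2/2\leq2N^2$.

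Both $N/t_0$ and $4/(\delta\epsilon\beta)$ are $O(R\ell^2/\gamma\beta^2)$, so (a) and (b) hold when $C_0$ is large enough.
\end{proof}

\subsection{Proof of Theorem~\ref{GapTheorem}}

We push a curve of very small height forward until its degree catches up with its genus. The image is then made up largely of unramified discs, and in the limit these discs are graphs of local symmetries of $\mu$. There are too few such symmetries to be compatible with equidistribution. The use of local symmetries comes from \cite{GNY}. The count of unramified discs is borrowed from the theory of laminar currents \cite{Dujardin,deThelin}.

We need the following consequence of Levin's theorem (\cite[Theorem 1]{Levin}; see also \cite[\S2]{GNY}).
\begin{itemize}
\item[(L)] Suppose $\varphi$ is not exceptional, and let $U$ be a disc centred on $J$. Let $\mathcal F$ be a family of nonconstant holomorphic maps $\psi:U\to\PP^1(\CC)$, compact for locally uniform convergence, such that each $\psi^*\mu$ is a positive multiple of $\mu|_U$. Then $\mathcal F$ is finite.
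\end{itemize}

\begin{proof}[Proof of Theorem~\ref{GapTheorem}]
Suppose that $V_n$ are irreducible curves, none of them a fibre, with $0<m(V_n)\to0$. We often omit the index $n$, and we pass to subsequences freely.

Let $a,b\geq1$ be the degrees of $p_1,p_2$ on $V$. The geometric genus of $V$ is less than $ab$. Let $X$ be the normalization of the union of the $e$ conjugates of $V$; it is a smooth curve over $k$. Choose $i,j\geq0$ with $b\leq d^i<db$ and $a\leq d^j<da$. Define maps $X\to\PP^1$ and numbers $A,\lambda$ by
\[
f=\varphi^i\circ p_1,\quad g=\varphi^j\circ p_2,\qquad A=\deg f=ed^ia,\qquad \lambda=\frac{\deg f}{\deg g}.
\]
Then $1/d\leq\lambda\leq d$. By Riemann--Hurwitz, the ramification divisor $\operatorname{Ram}(f)$ has degree at most $2A+2eab\leq4A$. Also
\begin{equation}\label{SmallPairing}
0<f^*\Lb\cdot g^*\Lb=ed^{i+j}m(V)\leq dA\,m(V)=o(A).
\end{equation}

\emph{Step 1: an energy estimate.} The bundle $\Nb=f^*\Lb-\lambda g^*\Lb$ has degree $0$ on every component of $X(\CC)$. So there is a continuous function $u$ on $X(\CC)$ with $dd^cu=f^*\mu-\lambda g^*\mu$. The bundle $\Nb-\Ob(u)$ is flat at $v$, and (H) gives
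\[
-2\lambda\,f^*\Lb\cdot g^*\Lb=\Nb^2=(\Nb-\Ob(u))^2-\delta\int du\wedge d^cu\leq-\delta\int du\wedge d^cu.
\]
Thus $\int_{X(\CC)}du\wedge d^cu\leq\eta_nA$, with $0<\eta_n\to0$.

\emph{Step 2: the probability measures $\rho_n=A^{-1}(f,g)_*f^*\mu$ converge to $\mu\times\mu$.} Let $V_n'$ be a component of the image of $(f,g)$. The ratio
\[
\frac{m(V_n')}{\deg V_n'}=\frac{f^*\Lb\cdot g^*\Lb}{\deg f+\deg g}
\]
is positive and tends to $0$, so no curve occurs as $V_n'$ for infinitely many $n$. Fix an admissible $\Phi$, and fix $\epsilon$ and $G$ as in Lemma~\ref{SmallSection}. For large $n$, the form $G$ pulls back to a nonzero section on $X$. Use this section to compute $f^*\Lb\cdot N(f^*\Lb+g^*\Lb)$. Its divisor contributes a sum of canonical heights, which is nonnegative, so
\[
N\,f^*\Lb\cdot g^*\Lb\ \geq\ -\delta N\epsilon A\int(\Phi^0+22\epsilon R)\,d\rho_n.
\]
By (\ref{SmallPairing}), $\liminf\int\Phi^0\,d\rho_n\geq-22\epsilon R$. Let $\epsilon\to0$, and apply the same argument to $-\Phi$. This gives convergence against all smooth functions.

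\emph{Step 3: unramified discs.} The measures $\tau_n=A^{-1}f_*(\operatorname{Ram}(f)+g^*\omega)$ have mass at most $4+d$, so we may assume that they converge. Since $J$ is uncountable, some point of $J$ is not an atom of the limit. Hence there is a disc $U$ centred on $J$ with $\tau_n(U)<1/10$ for all large $n$.

A component of $f^{-1}(U)$ with degree $l\geq2$ over $U$ carries at least $l-1\geq l/2$ ramification points, counted with multiplicity. Therefore $f$ has at least $4A/5$ inverse branches $s:U\to X(\CC)$ for which $\psi=g\circ s$ satisfies $\int_U\psi^*\omega\leq1/2$. These branches have disjoint images. By Step 1, for large $n$ at least $A/2$ of them also satisfy
\begin{equation}\label{BranchEnergy}
\int_Ud(u\circ s)\wedge d^c(u\circ s)\leq\eta_n^{1/2}.
\end{equation}
Call these branches good.

The holomorphic maps $\psi:U\to\PP^1(\CC)$ with $\int_U\psi^*\omega\leq1/2$ form a compact family $\mathcal K$, by Dufresnoy's theorem \cite[Theorem 6.1]{Hayman}. Let $\Pi_n$ be the measure on $\mathcal K$ that gives mass $1/A$ to $g\circ s$ for each good branch $s$. We may assume that $\Pi_n\to\Pi$, where $\Pi$ has mass at least $1/2$, and that $\lambda_n\to\lambda_\infty>0$.

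Each $\psi$ in the support of $\Pi$ is a limit of maps $\psi_n=g\circ s_n$ with $s_n$ good. By (\ref{BranchEnergy}) and Cauchy--Schwarz,
\[
\mu|_U-\lambda_n\psi_n^*\mu=dd^c(u\circ s_n)\longrightarrow0
\]
as distributions. Since $\mu$ has continuous potentials, $\psi_n^*\mu\to\psi^*\mu$. So $\lambda_\infty\psi^*\mu=\mu|_U$, and in particular $\psi$ is nonconstant. By (L) the support of $\Pi$ is finite, so $\Pi$ has an atom $\psi_0$.

For every continuous $\chi\geq0$ with compact support in $U\times\PP^1(\CC)$, we have
\[
\int\chi\,d\rho_n\geq\int_{\mathcal K}\int_U\chi(z,\psi(z))\,d\mu(z)\,d\Pi_n(\psi).
\]
Passing to the limit and using Step 2, we find that $\mu\times\mu$ gives the graph of $\psi_0$ mass at least $\Pi(\{\psi_0\})\mu(U)>0$. This contradicts Fubini's theorem, because $\mu$ has no atoms.
\end{proof}

We will need only one property of the curves of height zero.

\begin{lemma}\label{HeightZero}
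Suppose $m(V)=0$, and that $p_1,p_2$ have degrees $a,b\geq1$ on $V$. Then $b\,\hhat(x)=a\,\hhat(y)$ for all $(x,y)\in V(\kbar)$.
\end{lemma}

\begin{proof}
On the normalization of $V$, the bundle $b\Lb_1-a\Lb_2$ has degree $0$ and self-intersection $0$. By (H), the function $b\,\hhat(x)-a\,\hhat(y)$ is constant. It is $\leq0$ where $x$ is preperiodic and $\geq0$ where $y$ is preperiodic, so it vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{MainTheorem}}

Identify $\PP^1(\CC)$ with the unit sphere in $\RR^3$, and consider the dynamical balls
\[
U_t(z,r)=\{z' : |\varphi^j(z)-\varphi^j(z')|<r\text{ for }0\leq j\leq t\}.
\]
We begin with a standard estimate for their measure.

\begin{lemma}\label{BowenLemma}
For each $\eta>0$ there are $r,C>0$ such that $\mu(U_t(z,r))\leq Cd^{-(1-\eta)t}$ for all $z\in\PP^1(\CC)$ and all $t\geq0$.
\end{lemma}

\begin{proof}
No critical point in $J$ is periodic, so an orbit in $J$ meets each critical point at most once. The local degrees of all iterates of $\varphi$ at points of $J$ are therefore bounded by some $e_0$. Choose $j$ with $e_0\leq d^{\eta j}$. By compactness there is $r>0$ such that $\varphi^j$ is at most $e_0$-to-one, counting multiplicity, on every disc of radius $2r$ centred on $J$.

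If $U_t(z,r)$ contains a point $z'\in J$, then it lies in $U_t(z',2r)$. On the latter set $\varphi^{jl}$ is at most $e_0^l$-to-one, where $l=\lfloor t/j\rfloor$. Since $(\varphi^{jl})^*\mu=d^{jl}\mu$, that set has measure at most $(e_0/d^j)^l$.
\end{proof}

\begin{proposition}\label{RunProposition}
Suppose $\varphi$ is not exceptional, and let $0<\eta<1/12$. There is a constant $C$ with the following property. If $x$ is wandering, $k(x)=k(\varphi^n(x))$ has degree $D$ over $k$, and $\hhat(\varphi^n(x))\leq1$, then $n\leq CD^{3/4+3\eta}$.
\end{proposition}

\begin{proof}
By Northcott's theorem we may assume that $D$ is large. Suppose that $n>D^{3/4+3\eta}$. We write $X\lesssim X'$ to mean $X\leq(\log D)^{O(1)}X'$. Put
\[
s=\lceil D^{3/4+2\eta}\rceil,\qquad q=\lceil(\log D)^2\rceil,\qquad \kappa=D^{-1/4+\eta},
\]
and let $R=d^t$ be the least power of $d$ which is at least $D^{1/4}$.

The points $x_i=\varphi^{iq}(x)$, for $1\leq i\leq s$, all generate $k(x)$. Since $(s+1)q\leq n$, they satisfy
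\begin{equation}\label{Spacing}
0<\hhat(x_i)\leq d^{-q},\qquad \hhat(x_{i+1})=d^q\,\hhat(x_i),
\end{equation}
and $d^q$ exceeds any fixed power of $D$. Below, $\sigma$ and $\tau$ run over the $D$ embeddings of $k(x)$ in $\CC$ over $k$.

\emph{Step 1: test functions.} Let $\xi=(\xi_0,\ldots,\xi_t)\in(\RR^3)^{t+1}$ be a random vector with independent coordinates, each of which is a sum of $2q$ independent signs $\pm\frac12$. Define
\[
e_\xi(z)=\exp\Bigl(\sqrt{-1}\sum_{j=0}^t\xi_j\cdot\varphi^j(z)\Bigr),\qquad f_\xi=e_\xi-\int e_\xi\,d\mu,
\]
and $K(z,z')=\EE\,e_\xi(z)\overline{e_\xi(z')}$. Then $K(z,z')$ is the product of the numbers $\cos(\theta/2)^{2q}\leq e^{-q\theta^2/4}$, where $\theta$ runs over the coordinates of the vectors $\varphi^j(z)-\varphi^j(z')$. Hence $0\leq K\leq1$ and $K(z,z)=1$. With $r$ as in Lemma~\ref{BowenLemma}, we also have $K(z,z')\leq1/D$ unless $z'\in U_t(z,r)$. It follows that
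\begin{equation}\label{KernelMass}
\int K(z,z')\,d\mu(z')\leq\kappa\qquad\text{for all }z.
\end{equation}

Let $\Phi(z,z')$ be the real or imaginary part of $f_\xi(z)$, or of $f_\xi(z)f_{\xi'}(z')$, for any values $\xi,\xi'$ of the random vector. Then $\Phi$ has mean zero and Lipschitz constant $D^{O(1)}$. We claim that $\Phi/(\log D)^7$ is $R$-admissible.

Indeed, $\Phi$ is obtained by evaluating a smooth function on $\PP^1(\CC)^{2t+2}$ at the points $\varphi^j(z),\varphi^j(z')$, and the derivatives of that function of order at most $2$ are $O(q^2)$. So for some $\Xi=O(tq^2)$,
\[
dd^c\Phi\geq-\Xi\sum_{j=0}^t\bigl((\varphi^jp_1)^*\omega+(\varphi^jp_2)^*\omega\bigr).
\]
Recall that $(\varphi^j)^*\omega=d^j\mu+dd^c(g_0\circ\varphi^j)$, and put
\[
\Psi(z,z')=\Xi\sum_{j=0}^t\bigl(g_0(\varphi^j(z))+g_0(\varphi^j(z'))\bigr).
\]
Both $dd^c(\Phi+\Psi)$ and $dd^c\Psi$ are at least $-2\Xi R\,\Theta$, and both functions are $O((\log D)^6)$. The claim follows from $\Phi=(\Phi+\Psi)-\Psi$, after rescaling and adding $\frac12$ to each term.

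Let $\gamma\leq1$ be as in Theorem~\ref{GapTheorem}. For each $\beta\in[1/D,4]$, the conclusions of Theorem~\ref{TechnicalTheorem} and Corollary~\ref{OneVariable} therefore hold for $\Phi$ with
\begin{equation}\label{LambdaBound}
\Lambda\lesssim R/\beta^2.
\end{equation}
In particular $\Lambda\leq D^3$. By (\ref{Spacing}), all the points $x_i$ and $(x_i,x_j)$ have height at most $1/\Lambda$.

\emph{Step 2: a lower bound for the deviations.} Each $x_i$ has $D$ conjugates, so Corollary~\ref{OneVariable} and (\ref{LambdaBound}) give $|D^{-1}\sum_\sigma f_\xi(\sigma x_i)|^2\lesssim R/D$ for every $\xi$. Together with (\ref{KernelMass}), this yields
\[
\frac1{D^2}\sum_{\sigma,\tau}K(\sigma x_i,\tau x_i)=\EE\,\Bigl|\frac1D\sum_\sigma e_\xi(\sigma x_i)\Bigr|^2\leq3\kappa.
\]
Consider the real symmetric $D\times D$ matrices $\Gamma_i$ with entries
\[
\Gamma_i(\sigma,\tau)=\EE\,f_\xi(\sigma x_i)\overline{f_\xi(\tau x_i)}.
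\]
By (\ref{KernelMass}), this entry differs from $K(\sigma x_i,\tau x_i)$ by at most $2\kappa$. Hence $\operatorname{tr}\Gamma_i\geq D/2$ and $\operatorname{tr}\Gamma_i^2\leq7\kappa D^2$. As in the proof of Welch's bound \cite{Welch}, Cauchy--Schwarz gives
\[
\sum_{i,j}\operatorname{tr}(\Gamma_i\Gamma_j)\geq\frac1D\Bigl(\sum_i\operatorname{tr}\Gamma_i\Bigr)^2\geq\frac{s^2D}4.
\]
The terms with $i=j$ contribute at most $7s\kappa D^2\leq7s^2D^{1-\eta}$, so the others contribute at least $s^2D/8$. If $\xi'$ is an independent copy of $\xi$, then
\[
\operatorname{tr}(\Gamma_i\Gamma_j)=\EE\,\Bigl|\sum_\sigma f_\xi(\sigma x_i)f_{\xi'}(\sigma x_j)\Bigr|^2.
\]
Consequently, one of the functions $\Phi$ from Step 1 satisfies
\begin{equation}\label{LowerDeviation}
\sum_{i\neq j}\Delta_\Phi(x_i,x_j)^2\geq\frac{s^2}{16D}.
\end{equation}

\emph{Step 3: an upper bound for the deviations.} Put $\beta_0=D^{-1/2}/10$. For $\beta_0\leq\beta\leq4$, let $\nu(\beta)$ be the number of pairs $i\neq j$ with $|\Delta_\Phi(x_i,x_j)|\geq\beta$, and let $W$ be the curve given by Theorem~\ref{TechnicalTheorem}.

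A component of $W$ which is not a fibre has height $0$, by Theorem~\ref{GapTheorem}, and its degree is at most $D^3$. By Lemma~\ref{HeightZero} and (\ref{Spacing}), it contains no point $(x_i,x_j)$ with $i\neq j$.

If $W$ contains a fibre over $x_i$, then it contains all $D$ conjugates of that fibre. The $x_i$ have different heights and so are pairwise non-conjugate. Hence the fibres in $W$ account for at most $2s\Lambda/D$ pairs.

Finally, the points $(x_i,x_j)$ have disjoint Galois orbits of size $D$. So at most $\Lambda^2/D$ of the pairs counted by $\nu(\beta)$ lie outside $W$. By (\ref{LambdaBound}),
\[
\beta^2\nu(\beta)\lesssim\frac{R^2}{\beta^2D}+\frac{sR}{D}\lesssim D^{1/2}.
\]
Summing over $\beta=\beta_0,2\beta_0,4\beta_0,\ldots$, we obtain
\[
\sum_{i\neq j}\Delta_\Phi(x_i,x_j)^2\leq\frac{s^2}{100D}+D^{1/2}(\log D)^{O(1)}.
\]
Since $s^2/D\geq D^{1/2+4\eta}$, this contradicts (\ref{LowerDeviation}).
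\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
For exceptional maps the theorem follows from the polynomial bounds in \cite{Dobrowolski,Masser}. Suppose that $\varphi$ is not exceptional and that $\hhat(x)\leq1$. Let $n$ be the largest integer with $\hhat(\varphi^n(x))\leq1$, so that $\hhat(x)>d^{-n-1}$. The fields $k(\varphi^i(x))$ form a decreasing chain, which has at most $1+\log_2D$ distinct members. Apply Proposition~\ref{RunProposition} to each stretch of indices $i\leq n$ on which the field is constant. This gives $n\ll D^{3/4+3\eta}\log2D$, and it remains to take $3\eta<\eps$.
\end{proof}

\section{Application to elliptic curves}\label{EllipticSection}

We now prove Theorem~\ref{EllipticTheorem}. The pairs of iterates used above are replaced by pairs of multiples $(aP,bP)$. The lower bound for the deviations comes from the Fej\'er kernel, as in the work of Blanksby and Montgomery \cite{BM} on the multiplicative group.

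In view of Laurent's theorem \cite{Laurent}, we may assume that $E$ has no complex multiplication. Let $x:E\to\PP^1$ be a Weierstrass coordinate, and let $\varphi$ be the Latt\`es map with $\varphi\circ x=x\circ[2]$. Then $\hhat(x(Q))=2\hhat_E(Q)$, and $\mu$ is the image of Haar measure. For coprime integers $p,q$ and a point $Q_0\in E(\kbar)$, let $V(p,q,Q_0)\subset Y$ be the image of the curve
\[
\{(Q,Q')\in E^2 : pQ+qQ'=Q_0\}.
\]
The preimage of $V(p,q,Q_0)$ in $E^2$ is the union of the curves $\pm pQ\pm qQ'=Q_0$. Thus $V(p,q,Q_0)$ determines $|p|$, $|q|$ and $\pm Q_0$. Since $x\times x$ has degree $4$, we also have
\begin{equation}\label{TranslateDegree}
p^2+q^2\leq2\deg V(p,q,Q_0).
\end{equation}

The following lemma takes the place of Theorem~\ref{GapTheorem}.

\begin{lemma}\label{GalateauLemma}
There are an absolute constant $\lambda$ and a constant $c>0$ such that every irreducible curve $V\subset Y_\kbar$ with $m(V)<c\,(\log(3\deg V))^{-\lambda}$ is of the form $V(p,q,Q_0)$.
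\end{lemma}

\begin{proof}
Galateau's theorem \cite{Galateau} applies to $E^2$, since $E$ has a positive density of ordinary primes. It says that an irreducible curve $\tilde V\subset E^2$ which is not a translate of an elliptic subgroup has essential minimum at least
\[
c'(\deg\tilde V)^{-1}(\log(3\deg\tilde V))^{-\lambda}.
\]
Apply it to a component $\tilde V$ of the preimage of $V$, with the polarization pulled back from $Y$. This component has essential minimum $e(V)$ and degree at most $4\deg V$. Now use (Z). As $\operatorname{End}(E)=\ZZ$, every translate of an elliptic subgroup has the form $pQ+qQ'=Q_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{EllipticTheorem}]
We use induction on $D$. Bounded values of $D$ are covered by Northcott's theorem, so assume $D$ is large. Suppose first that $k(lP)$ has index $h>1$ in $k(P)$ for some $l\geq1$. The trace of $P$ down to $k(lP)$ is the sum of $hP$ and a torsion point. It has height $h^2\hhat_E(P)$ and degree at most $D/h$, so the bound for $P$ follows from the bound for its trace.

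We may therefore assume that $k(lP)=k(P)$ for all $l\neq0$. Each $x(lP)$ then has at least $D/2$ conjugates. With $\lambda$ as in Lemma~\ref{GalateauLemma}, put
\[
A=\lambda+4,\qquad n=\lceil D^{1/2}(\log D)^{A+1}\rceil,\qquad \beta_0=D^{-1/2}/10,
\]
and $\Lambda(\beta)=\beta^{-2}(\log D)^A$. We will derive a contradiction from the assumption
\begin{equation}\label{Assumption}
4n^2\hhat_E(P)\leq1/\Lambda(\beta_0).
\end{equation}
This proves the theorem with $\kappa_0=3A+2$.

Identify $E(\CC)$ with $\RR^2/\ZZ^2$, with coordinates $(\theta_1,\theta_2)$. For integers $0\leq a,b<n$, put
\[
c_{a,b}=\cos(2\pi a\theta_1)\cos(2\pi b\theta_2),\qquad \beta_{a,b}=\frac1D\sum_\sigma c_{a,b}(\sigma P).
\]
Let $w_0=1$ and $w_a=2(1-a/n)$ for $a\geq1$. The Fej\'er kernel $F(\theta)=\sum_{a<n}w_a\cos(2\pi a\theta)$ is nonnegative, and $F(0)=n$. Moreover,
\[
\sum_{a<n}w_a\cos(2\pi a\theta)\cos(2\pi a\theta')=\tfrac12\bigl(F(\theta-\theta')+F(\theta+\theta')\bigr).
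\]
Expand $\sum w_aw_b\beta_{a,b}^2$ as a sum over pairs of conjugates, and keep only the diagonal terms. This shows that the sum is at least $n^2/4D$, and hence
\begin{equation}\label{Fejer}
\sum_{(a,b)\neq(0,0)}\beta_{a,b}^2\geq\frac{n^2}{16D}-\frac14.
\end{equation}

The functions $c_{a,b}$ are even, so they descend to $\PP^1(\CC)$. There they are H\"older of exponent $1/2$, with constant $O(a+b)$. For $(a,b)\neq(0,0)$ they have mean zero. The pullback of $\Theta$ to $E(\CC)^2$ is a flat K\"ahler form. So there is a constant $C_E$ such that $c_{a,b}(z)/C_E$ is $(a^2+b^2)$-admissible, and such that $\Phi/C_E$ is $1$-admissible for
\[
\Phi(z,z')=c_{1,0}(z)\,c_{0,1}(z').
\]
The points $P_{a,b}=(x(aP),x(bP))$ satisfy $\Delta_\Phi(P_{a,b})=\beta_{a,b}$.

Fix $\beta\in[\beta_0,1]$ and write $\Lambda=\Lambda(\beta)$. Apply Theorem~\ref{TechnicalTheorem} to $\Phi/C_E$, with threshold $\beta/C_E$ and $\gamma=(\log D)^{-\lambda-1}$. Our value of $\Lambda$ is permitted, since $D$ is large. By (\ref{Assumption}), every $P_{a,b}$ has height at most $1/\Lambda$. By Lemma~\ref{GalateauLemma}, every component of $W$ has the form $V(p,q,Q_0)$. We count the pairs $(a,b)\neq(0,0)$ with $|\beta_{a,b}|\geq\beta$ in three cases.

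\emph{Case 1: $P_{a,b}\notin W$.} The Galois orbits of the points $P_{a,b}$ have size at least $D/2$. They are disjoint, as one sees from the heights of the coordinates. So there are at most $2\Lambda^2/D$ such pairs.

\emph{Case 2: $P_{a,b}$ lies on a component $V(p,q,Q_0)$ with $Q_0\neq0$.} Then $Q_0=lP$, where $l=\pm pa\pm qb\neq0$. The component has at least $D/2$ conjugates, all contained in $W$. Hence there are at most $2\Lambda/D$ conjugacy classes of such components. Each class determines $|p|$, $|q|$ and, through $\hhat_E(Q_0)$, also $|l|$. So each class accounts for at most $4n$ pairs, and the total is at most $8n\Lambda/D$.

\emph{Case 3: $P_{a,b}$ lies on a component $V(p,q,0)$.} Then $(a,b)=l\,(|q|,|p|)$ for some $l\geq1$. Put $\psi=c_{|q|,|p|}$ and $R=p^2+q^2$. We have $\beta_{a,b}=\Delta_\psi(x(lP))$, and (\ref{Assumption}) gives
\[
\hhat(x(lP))=\frac{2(a^2+b^2)}{R}\,\hhat_E(P)\leq\frac1{R\Lambda}.
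\]
Corollary~\ref{OneVariable}, with $R\Lambda$ in place of $\Lambda$, leaves at most $2R\Lambda/D$ values of $l$. By (\ref{TranslateDegree}), the sum of $R$ over the components of $W$ is at most $2\Lambda$. So the total is at most $4\Lambda^2/D$.

Altogether there are at most $(6\Lambda^2+8n\Lambda)/D$ pairs. Summing over $\beta=\beta_0,2\beta_0,4\beta_0,\ldots$, we obtain
\[
\sum_{(a,b)\neq(0,0)}\beta_{a,b}^2\leq\frac{n^2}{100D}+O\bigl((\log D)^{2A}\bigr)+O\Bigl(\frac{n(\log D)^{A+1}}{D}\Bigr).
\]
Since $n^2/D\geq(\log D)^{2A+2}$, this contradicts (\ref{Fejer}).
\end{proof}

\end{document}
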